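\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{table}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\OPT}{\mathsf{OPT}}

\title{Sparse Semidefinite Programming\\ Below Matrix Multiplication Time}
\author{Claude}
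\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The semidefinite programs (SDPs) behind the Lov\'asz theta function, the sum-of-squares hierarchy and Lyapunov inequalities have an $n\times n$ variable, up to $m=\Theta(n^2)$ constraints, and a constraint map that is cheap to apply. The fastest known high-accuracy solver spends $m^\omega$ operations on them, the cost of inverting one dense Hessian. We go below this cost. If the constraint map and its adjoint can be applied in $\T_\A$ operations, our interior point method reaches accuracy $\delta$ in
\[
O^*\big((m+n)(\T_\A+n^\omega)\log(n/\delta)\big)
\]
arithmetic operations. For $m\ge n$, each bit of accuracy thus costs as much as solving one Newton system by conjugate gradient.

With current matrix multiplication bounds, a refinement lowers the cost of the programs above from $m^{2.25}$ to $m^{2.0625}$. In particular, the Lov\'asz theta function takes $n^{4.125}$ operations instead of $n^{4.5}$. A second algorithm breaks the same barrier for sparse block-diagonal SDPs with arbitrary block sizes. Our bounds count exact operations on real numbers, and we do not claim them for bit complexity.
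\end{abstract}

\section{Introduction}

Semidefinite programming is the common language of many convex relaxations. Three of its best known uses are the Lov\'asz theta function \cite{lov79}, the sum-of-squares hierarchy \cite{las01,par03}, and the matrix inequalities of control theory \cite{befb94}. We work with the following standard form.

\begin{definition}[Semidefinite programming]\label{def:sdp}
The input consists of symmetric $n\times n$ matrices $C,A_1,\dots,A_m$ and a vector $b\in\R^m$. Write $\A(y)=\sum_i y_iA_i$ and $\A^*(X)=(\langle A_i,X\rangle)_{i\in[m]}$. The primal and dual programs are
\[
\max\{\langle C,X\rangle:\ \A^*(X)=b,\ X\succeq0\},\qquad
\min\{b^\top y:\ S=\A(y)-C\succeq0\}.
\]
\end{definition}

\paragraph{The cost of one Hessian.}
Jiang, Kathuria, Lee, Padmanabhan and Song \cite{jklps20} solve this problem to high accuracy in time $O^*(\sqrt n(mn^2+m^\omega+n^\omega))$, where $\omega\le9/4$ \cite{oai26} is the exponent of matrix multiplication.\footnote{$O^*$ hides factors $(m+n)^{o(1)}$. In the introduction it also hides logarithmic factors in the accuracy.} They name the three terms as natural barriers. The term $m^\omega$ pays for inverting the Hessian. Huang, Jiang, Song, Tao and Zhang \cite{hjstz22} showed that for $m=\Omega(n^2)$ the whole SDP costs only $O^*(m^\omega)$, as much as one dense linear system.

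For dense inputs this is a natural place to stop. But the three families above are not dense. They have $m=\Theta(n^2)$ constraints and are described by $O(m)$ numbers. Their Hessian is dense all the same, and no known solver profits from the short description. Cutting plane methods \cite{lsw15,jlsw20} do use sparsity, but they pay $m^3$. This leads to the question we study:
\begin{center}
{\em Can a sparse SDP be solved in less time than it takes to invert its Hessian once?}
\end{center}

\subsection{Our results}

We answer this question positively in the arithmetic model. Let $\T_\A$ be the cost of applying $\A$ or $\A^*$, and let $\nnz(A)$ be the number of nonzero entries in $A_1,\dots,A_m$.

\begin{theorem}[Main result, informal version of Theorem~\ref{thm:main}]\label{thm:intro}
A randomized interior point method solves a general SDP in $O^*((m+n)(\T_\A+n^\omega))$ arithmetic operations. With current bounds on rectangular matrix multiplication, it uses
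\[
O^*\big((m+n)\cdot\nnz(A)+mn^{17/8}+n^{13/4}\big)
\]
operations.
\end{theorem}

\noindent The first bound can be read as follows:
\begin{itemize}
\item $\T_\A+n^\omega$ is the cost of multiplying the Hessian by a vector.
\item $m$ is the number of such products that conjugate gradient needs for one Newton system.
\item $n$ is the number of first-order steps with which we halve the duality gap.
\end{itemize}

Table~\ref{tab:compare} compares solvers on sparse programs with $m=\Theta(n^2)$. There our first bound is $n^{2+\omega}$, which is polynomially smaller than $m^\omega=n^{2\omega}$ for every $\omega>2$. More generally, suppose $\nnz(A)\le n^{17/8}$ and take $\omega=9/4$. Then our second bound improves on the $\sqrt n\,m^\omega$ term of \cite{jklps20} once $m>n^{1.3}$, and it is below $m^\omega$ once $m>n^{1.7}$.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
{\bf Reference} & {\bf Method} & $\omega=3$ & $\omega=9/4$\\ \hline
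\cite{lsw15,jlsw20} & cutting plane & $n^6$ & $n^6$\\ \hline
\cite{nn94,jklps20} & one inversion per Newton step & $n^{6.5}$ & $n^5$\\ \hline
Folklore & conjugate gradient in each Newton step & $n^{5.5}$ & $n^{4.75}$\\ \hline
\cite{hjstz22} & inverse maintenance & $n^6$ & $n^{4.5}$\\ \hline
This paper & one implicit inverse per bit of accuracy & $n^5$ & $n^{4.125}$\\ \hline
\end{tabular}
\caption{Arithmetic cost for $m=\Theta(n^2)$ and $\nnz(A)=O(n^2)$, up to $O^*$ factors.}\label{tab:compare}
\end{table}

\begin{corollary}[Applications]\label{cor:apps}
The Lov\'asz theta function of an $n$-vertex graph can be computed to high accuracy in $O^*(n^{4.125})$ operations. For fixed $d$, the degree-$2d$ sum-of-squares relaxation of optimizing a polynomial over $\{\pm1\}^v$ can be solved in $O^*(v^{4.125d})$ operations.
\end{corollary}

The previous exponent was $4.5$ in both cases. The exponent $4.125$ also holds for matrix inequalities built from a constant number of dense products, such as $F^\top Y+YF\preceq -I$.

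Some relaxations add many small constraints, for example the $n^2$ inequalities $X_{ij}\ge0$. Placing them on the diagonal of one large matrix would make Theorem~\ref{thm:intro} too weak. Our second result treats every block structure.

\begin{theorem}[Block-diagonal programs, informal version of Theorem~\ref{thm:block}]
An SDP with blocks of orders $q_1,\dots,q_k$, where $N=\sum_jq_j^2$ and $\nnz(A)=O(N^{9/8})$, can be solved in $O^*(N^{2.2})$ operations.
\end{theorem}

When $m=\Theta(N)$, a single dense Newton system already costs $N^{2.25}$ with current bounds.

\subsection{Technique overview}

\subsubsection{Newton systems and Krylov methods}

At a slack matrix $S\succ0$, the Hessian of the log barrier acts by
\begin{equation}\label{eq:hess}
Hh=\A^*\big(S^{-1}\A(h)S^{-1}\big).
\end{equation}
So $H$ is cheap to apply although it is dense. Fix $m=\Theta(n^2)$ for this overview. Conjugate gradient solves one system in $H$ faster than inversion does. But the classical method meets $\sqrt n$ different Hessians, and this uses up the gain. Maintaining an explicit inverse does not help either: one product with a dense $m\times m$ matrix in each of $\sqrt n$ iterations already costs $n^{4.5}=m^{9/4}$. We need few Hessians, and we need to solve each system in far fewer than $m^2$ operations.

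\subsubsection{Our techniques}

\paragraph{One Hessian for each halving of the gap.}
We do not follow the central path step by step. From a feasible pair $(X,S)$ with gap about $n\mu$, we aim directly at the central point for $\mu/2$. Scale so that $S=I$ and the target satisfies $X_*S_*=I$. The target is then a solution of the convex feasibility problem
\begin{equation}\label{eq:lmi}
\begin{pmatrix}X'&I\\ I&S'\end{pmatrix}\succeq0,\qquad (X',S')\text{ satisfies the linear constraints},\qquad\langle X',S'\rangle=n.
\end{equation}
The last equation is affine on pairs that satisfy the linear constraints.

Two properties make \eqref{eq:lmi} easy, whatever the conditioning of the SDP. Its solution has norm $O(n)$. Also, a constant additive violation of the matrix inequality is harmless, because averaging with the old pair removes it. Hence $O(n)$ steps of an accelerated reflection method suffice. Every step projects onto the same affine space, so it uses the same Hessian.

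\paragraph{An implicit inverse with subquadratic solves.}
We now have $n$ solves with one matrix $H$, each depending on the previous one. We use the block Krylov factorization of Eberly, Giesbrecht, Giorgi, Storjohann and Villard \cite{eggsv07}. If a product with $H$ costs $T$, then building the factorization costs $O^*(mT)$, and a later solve costs only $O^*(m\sqrt T)$. Since $T\ge n^2$, all $n$ solves together cost no more than the build. The build multiplies $H$ by many vectors at once, so rectangular matrix multiplication speeds it up.

\paragraph{Weights for many blocks.}
With many small blocks, $n$ solves per phase are too many, and we return to short steps. A rank-one change in a block of order $q$ changes the Hessian by rank $q$. We give that block weight $q$ in the barrier, so that it moves more slowly. Then $K$ steps change an approximate Hessian by rank about $K^2$ for every block structure. We absorb these changes by the Woodbury identity on top of the implicit inverse.

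\subsubsection{Limitations}

Like the bounds in Table~\ref{tab:compare}, ours count arithmetic operations. The distinction matters more for us, because Krylov bases are very ill-conditioned. Rounding would require long words, and we prove no improvement in bit complexity. We also gain nothing for dense inputs, or for $m\approx n$ as in the Max-Cut relaxation.

For $m=\Theta(n^2)$ little room seems to remain in this model. The constraints can encode an arbitrary sparse linear system in $m$ unknowns, and we know of no algorithm for those that uses $m^{2-\Omega(1)}$ operations.

\subsection{Related work}

\paragraph{High-accuracy SDP solvers.}
Besides the works above, Song and Zhang \cite{sz26} obtain $O^*(n^\omega+n^2m^{3/2})$ for $m\le n$. Jiang, Natura and Weinstein \cite{jnw22} speed up sum-of-squares optimization by maintaining a dense inverse. Krylov solvers have long been used inside SDP codes \cite{tk02}.

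\paragraph{Block Krylov methods.}
Section~\ref{sec:inverse} restates the construction of \cite{eggsv07} in the form we need, and we claim no novelty for it. Peng and Vempala \cite{pv21} proved a finite-precision version for one linear system. Ghadiri, Peng and Vempala \cite{gpv21} combined that version with low-rank updates for $p$-norm regression, a pattern that Section~\ref{sec:block} follows. Ghadiri \cite{gha23} examines the obstacles to doing the same for linear programs in bit complexity.

\paragraph{First-order steps inside interior point methods.}
Gradient steps preconditioned by a stale Hessian go back to Nesterov and Nemirovski \cite{nn91}. Related recent methods include \cite{lmyz21,vla23,xf24}. Our invariant is a version of the standard wide neighborhood \cite{mz98}. Our inner loop is Halpern's iteration \cite{hal67}, with the step sizes and analysis of Sabach and Shtern \cite{ss17}.

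\section{Preliminaries}

\subsection{Notation}

We write $\Sym^n$ for the symmetric $n\times n$ matrices, with $\langle X,Y\rangle=\tr[XY]$. The norms $\|\cdot\|_F$, $\|\cdot\|_\op$ and $\|\cdot\|_1$ of a matrix are its Frobenius, operator and Schatten-$1$ norms. For $M\in\Sym^n$, let $M_+$ be its projection onto the positive semidefinite cone, and let $|M|=2M_+-M$.

Field operations on reals, comparisons, square roots and drawing a random integer have unit cost. From now on $O^*$ hides only factors $(m+n)^{o(1)}$. We take $\T_\A\ge m$. For explicitly given matrices, $\T_\A=O(\nnz(A)+n^2)$.

As in \cite{jklps20}, we assume that the $A_i$ are linearly independent, that the primal is feasible, and that we know $R>0$ with $\|X\|_\op\le R$ for all feasible $X$. We also use the same kind of output guarantee.

\begin{definition}[$\delta$-solution]
A matrix $X\succeq0$ is a $\delta$-solution if
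\[
\langle C,X\rangle\ge\OPT-\delta\|C\|_\op R
\quad\text{and}\quad
\|\A^*(X)-b\|_1\le\delta\Big(R\sum_i\|A_i\|_1+\|b\|_1\Big).
\]
\end{definition}

A pair $(X,S)\in\Sym^n\times\Sym^n$ is \emph{affine-feasible} if $\A^*(X)=b$ and $S=\A(y)-C$ for some $y$. In that case $\langle X,S\rangle=b^\top y-\langle C,X\rangle$. So if both matrices are positive semidefinite, the value of $X$ is within $\langle X,S\rangle$ of optimal.

\subsection{Useful facts}

Products, inverses and Cholesky factors of $n\times n$ matrices cost $O^*(n^\omega)$.

\begin{fact}[\cite{oai26}, {\cite[Corollary 1.2]{uzn26}}]\label{fact:mm}
We have $\omega\le9/4$. An $n\times n$ matrix can be multiplied by an $n\times n^2$ matrix in $O^*(n^{25/8})$ operations.
\end{fact}

\begin{fact}[Central path \cite{nn94,ren01}]\label{fact:center}
If some affine-feasible pair is positive definite, then for every $\mu>0$ there is a positive definite affine-feasible pair with $XS=\mu I$.
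\end{fact}

\begin{fact}[Block Hankel inversion, {\cite[Section 4 and Appendix]{eggsv07}}]\label{fact:hankel}
Let $G$ be a nonsingular block Hankel matrix with $p\times p$ blocks of order $s$. In $O^*(ps^\omega)$ operations one can write $G^{-1}=G_1G_2-G_3G_4$, where each $G_i$ is block Hankel or block Toeplitz with the same block structure and is given by its $O(p)$ defining blocks.
\end{fact}

\section{An Implicit Inverse}\label{sec:inverse}

\begin{lemma}[Implicit inverse, after \cite{eggsv07}]\label{lem:inverse}
Let $H\in\Sym^m$ be positive definite. Suppose $H$ can be multiplied by any $m\times r$ matrix in $\T_H(r)\ge mr$ operations. For $1\le s\le m$, a randomized algorithm builds a data structure in
\[
O^*\Big(\frac ms\,\T_H(s)+ms^{\omega-1}\Big)
\]
operations. Afterwards, for every $r\le s$ and $V\in\R^{m\times r}$, it computes $H^{-1}V$ exactly in
\[
O^*\Big(\frac ms\,\T_H(r)+msr^{\omega-2}\Big)
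\]
operations. If the random integers are drawn from $\{1,\dots,Q\}$, the build fails with probability at most $4m^2/Q$.
\end{lemma}

\begin{proof}
Let $p=\lceil m/s\rceil$, and pad $H$ with an identity block to order $ps\le2m$. Let $U\in\R^{ps\times s}$ be a stack of $p$ copies of $I_s$. Put
\[
D=\diag(d_1I_s,\dots,d_pI_s),\qquad M=DHD,\qquad K=[\,U,\ MU,\ \dots,\ M^{p-1}U\,].
\]

We claim that $\det K$ is a nonzero polynomial in $d_1,\dots,d_p$. This is clear for $p=1$. For $p>1$ set $d_p=0$. Let $U',M',K'$ be the same objects for the leading principal submatrix of $H$ of order $(p-1)s$, which is positive definite. Then
\[
K=\begin{pmatrix}U'&M'K'\\ I_s&0\end{pmatrix},\qquad \det K=\pm\det M'\cdot\det K',
\]
and the claim follows by induction. The degree of $\det K$ is at most $sp(p-1)\le4m^2$. By the Schwartz--Zippel lemma, random $d_j\in\{1,\dots,Q\}$ make $K$ invertible with the stated probability.

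The matrix $G=K^\top MK$ is then positive definite. It is block Hankel with blocks $U^\top M^{i+j+1}U$ for $0\le i,j<p$, and
\[
H^{-1}=DK\,G^{-1}K^\top D .
\]
To build the structure, compute $M^jU$ for $j<2p$, form the defining blocks of $G$, and apply Fact~\ref{fact:hankel}. Multiplying $r$ columns by $D$, $U$ or $U^\top$ costs $O(mr)$, so the build has the stated cost.

For a solve, multiplying by $K^\top$ takes $p-1$ products with $M$. So does multiplying by $K$, by Horner's rule. A product with $G_i$ is a product of an $s\times s$ and an $s\times r$ polynomial matrix of degree $O(p)$. By fast evaluation and interpolation it costs $O^*(p\cdot(s/r)^2r^\omega)=O^*(msr^{\omega-2})$.
\end{proof}

We always take $Q$ to be a large enough polynomial in $mn/\delta$. Then all builds in a run succeed with probability at least $1-\delta$. This is our only use of randomness.

\section{Main Theorem}

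\begin{theorem}[Main result, formal]\label{thm:main}
Let $0<\delta\le0.01$. There is an algorithm that outputs a $\delta$-solution of the SDP in Definition~\ref{def:sdp} with probability at least $1-\delta$. Its number of arithmetic operations is at most $\log(n/\delta)$ times each of the following.
\begin{enumerate}
\item[(i)] $O^*((m+n)(\T_\A+n^\omega))$.
\item[(ii)] $O^*((m+n)\nnz(A)+mn^{17/8}+n^{13/4})$, if the $A_i$ are given explicitly.
\item[(iii)] $O^*(mn^{17/8}+n^{13/4})$, if $\A$ is given as a sum of $O(1)$ maps $y\mapsto F\,Y(y)\,G$. Here $F,G\in\R^{n\times n}$ are arbitrary, and $Y:\R^m\to\R^{n\times n}$ is linear with $O(n^2)$ nonzero coefficients.
\end{enumerate}
Bound (i) holds with $\omega$ replaced by the exponent of any matrix multiplication algorithm, including the cubic one.
\end{theorem}

Section~\ref{sec:phase} gives the algorithm, Section~\ref{sec:runtime} bounds its cost, and Section~\ref{sec:init} supplies the starting point.

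\section{Halving the Gap with One Hessian}\label{sec:phase}

\subsection{Main result for one phase}

\begin{definition}[Centered pair]
An affine-feasible pair $(X,S)$ is \emph{$\mu$-centered} if
\[
S\succ0,\qquad X\succeq\tfrac\mu2S^{-1},\qquad\langle X,S\rangle\le2n\mu .
\]
\end{definition}

\begin{theorem}[One phase]\label{thm:phase}
Given a $\mu$-centered pair $(X,S)$, Algorithm~\ref{alg:phase} returns a $(\mu/2)$-centered pair. It solves $O(n)$ linear systems, all with the Hessian $H$ at $S$. Its other work is $O^*(n(\T_\A+n^\omega))$.
\end{theorem}

\begin{algorithm}[h]
\caption{One phase}\label{alg:phase}
\begin{algorithmic}[1]
\Procedure{Halve}{$X,S,\mu$}
\State Factor $S=LL^\top$ and pass to the coordinates \eqref{eq:scale}
\State $Z\gets0\in\Sym^{2n}$
\For{$k=0,\dots,100n-1$}
\State $Z\gets\frac k{k+2}\,|2\Pi(Z)-Z|$ \Comment{Frobenius error at most $1/(1000n)$}
\EndFor
\State Let $X',S'$ be the diagonal blocks of $\Pi(Z)$ \Comment{$\Pi$ projects onto the space \eqref{eq:V}}
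\State $X^+\gets\frac34X'+\frac14X$,\quad $S^+\gets\frac34S'+\frac14I$
\State \Return $(X^+,S^+)$ in the original coordinates
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{The feasibility problem}

Write $S=LL^\top$. For the rest of this section we transform primal and dual matrices by
\begin{equation}\label{eq:scale}
X'\mapsto\tfrac2\mu L^\top X'L,\qquad S'\mapsto L^{-1}S'L^{-\top}.
\end{equation}
In these coordinates the given pair satisfies
\begin{equation}\label{eq:given}
S=I,\qquad X\succeq I,\qquad\tr X\le4n .
\end{equation}
A positive definite affine-feasible pair $(X',S')$ is $(\mu/2)$-centered exactly when $X'\succeq\frac12S'^{-1}$ and $\langle X',S'\rangle\le2n$.

Let $\B(h)=L^{-1}\A(h)L^{-\top}$, and let $\cL$ be the range of $\B$. By \eqref{eq:hess} we have $\B^*\B=H$, so the orthogonal projection onto $\cL$ is $P=\B H^{-1}\B^*$. The affine-feasible pairs are those with $X'\in X+\cL^\perp$ and $S'\in I+\cL$. For them $\langle X'-X,S'-I\rangle=0$, that is,
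\begin{equation}\label{eq:gap}
\langle X',S'\rangle=\tr X'+\langle X,S'\rangle-\tr X .
\end{equation}
The gap is therefore an affine function on affine-feasible pairs, and
\begin{equation}\label{eq:V}
\cV=\left\{\begin{pmatrix}X'&I\\ I&S'\end{pmatrix}:\ (X',S')\text{ affine-feasible},\ \langle X',S'\rangle=n\right\}
\end{equation}
is an affine subspace of $\Sym^{2n}$. Let $\Pi$ be the orthogonal projection onto $\cV$.

\begin{lemma}[A solution of small norm]\label{lem:radius}
There is $Z_*\in\cV$ with $Z_*\succeq0$ and $\|Z_*\|_F\le5n$.
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:center} with parameter $\mu/2$. In the new coordinates it gives an affine-feasible pair with $S_*\succ0$ and $X_*=S_*^{-1}$. The corresponding block matrix $Z_*$ lies in $\cV$. It is positive semidefinite because its Schur complement is zero. By \eqref{eq:given} and \eqref{eq:gap},
\[
\|Z_*\|_F\le\tr X_*+\tr S_*\le\tr X_*+\langle X,S_*\rangle=n+\tr X\le5n.\qedhere
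\]
\end{proof}

\begin{lemma}[Constant accuracy suffices]\label{lem:round}
Let $Z\in\cV$ have diagonal blocks $X',S'$, and suppose $Z\succeq-\frac13I$. Then $X^+=\frac34X'+\frac14X$ and $S^+=\frac34S'+\frac14I$ form a $(\mu/2)$-centered pair.
\end{lemma}

\begin{proof}
The pair is affine-feasible, as a convex combination of two affine-feasible pairs. By \eqref{eq:gap}, its gap is $\frac34n+\frac14\tr X\le\frac74n$.

The matrix $Z+\frac13I$ is positive semidefinite and has off-diagonal block $I$. If $(S'+\frac13I)v=0$, then $(0,v)$ is in its kernel, which forces $v=0$. So $S'+\frac13I\succ0$, and the Schur complement gives $X'+\frac13I\succeq(S'+\frac13I)^{-1}$. Since $S^+=\frac34(S'+\frac13I)$ and $X\succeq I$,
\[
X^+\succeq\tfrac34\big(X'+\tfrac13I\big)\succeq\tfrac34\big(S'+\tfrac13I\big)^{-1}=\tfrac9{16}(S^+)^{-1}.\qedhere
\]
\end{proof}

\subsection{Convergence of the inner loop}

Define $\mathsf F(Z)=|2\Pi(Z)-Z|$. This is the reflection in $\cV$ followed by the reflection in the positive semidefinite cone. Reflections in closed convex sets are nonexpansive, so $\mathsf F$ is nonexpansive in the Frobenius norm. It fixes $Z_*$.

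\begin{lemma}[Convergence]\label{lem:halpern}
The final matrix $Z$ of Algorithm~\ref{alg:phase} satisfies $\Pi(Z)\succeq-\frac13I$.
\end{lemma}

\begin{proof}
First consider the exact iterates $Z_0=0$ and $Z_{k+1}=\frac k{k+2}\mathsf F(Z_k)$. Put $\rho=5n$. By induction,
\[
\|Z_{k+1}-Z_*\|_F\le\tfrac k{k+2}\|Z_k-Z_*\|_F+\tfrac2{k+2}\|Z_*\|_F\le\rho .
\]
Hence $\|\mathsf F(Z_k)\|_F\le2\rho$ for all $k$. For $k\ge1$ we have
\[
Z_{k+1}-Z_k=\tfrac k{k+2}\big(\mathsf F(Z_k)-\mathsf F(Z_{k-1})\big)+\tfrac2{(k+1)(k+2)}\mathsf F(Z_{k-1}).
\]
So $a_k=k(k+1)\|Z_k-Z_{k-1}\|_F$ satisfies $a_1=0$ and $a_{k+1}\le a_k+4\rho$. This gives $\|Z_{k+1}-Z_k\|_F\le4\rho/(k+2)$, and therefore
\[
\|\mathsf F(Z_k)-Z_k\|_F\le\tfrac2{k+2}\|\mathsf F(Z_k)\|_F+\|Z_{k+1}-Z_k\|_F\le\frac{8\rho}{k+2}.
\]
For $k=100n$ this is less than $0.4$.

Let $M=2\Pi(Z_k)-Z_k$. Then $\mathsf F(Z_k)-Z_k=2M_+-M-Z_k=2(M_+-\Pi(Z_k))$. Since $M_+\succeq0$, it follows that $\Pi(Z_{100n})\succeq-0.2I$.

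Finally, $\mathsf F$ is nonexpansive, so the errors in Algorithm~\ref{alg:phase} at most add up. Each computed iterate is within $0.1$ of the exact one. As $\Pi$ is also nonexpansive, the computed matrix satisfies $\Pi(Z)\succeq-0.3I$.
\end{proof}

\subsection{Cost of one step}

\begin{lemma}[One step]\label{lem:step}
Each step of Algorithm~\ref{alg:phase} takes $O(1)$ solves with $H$ and $O^*(\T_\A+n^\omega)$ further operations.
\end{lemma}

\begin{proof}
\emph{The projection.} Let $Z_{11},Z_{22}$ be the diagonal blocks of $Z$. Ignoring the gap constraint in \eqref{eq:V}, the projection of $Z$ has off-diagonal block $I$ and diagonal blocks
\[
X'=Z_{11}-P(Z_{11}-X),\qquad S'=I+P(Z_{22}-I).
\]
By \eqref{eq:gap}, the gradient of the gap within this larger affine space is $E=\diag(I-P(I),\,P(X))$. It is nonzero, since $I\in\cL$ and $X\in\cL^\perp$ would give $\tr X=0$. Subtracting $(\langle X',S'\rangle-n)E/\|E\|_F^2$ yields $\Pi(Z)$. Each application of $P$ takes one solve, one application each of $\A$ and $\A^*$, and four matrix products.

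\emph{The absolute value.} Let $M=2\Pi(Z)-Z$. The proof of Lemma~\ref{lem:halpern} gives $\|M-Z_*\|_F=\|Z-Z_*\|_F\le5n+1$, so $\|M\|_F\le11n$. Iterate
\[
Y_0=11nI,\qquad Y_{j+1}=\tfrac12\big(Y_j+Y_j^{-1}M^2\big).
\]
Each $Y_j$ is a positive definite function of $M$. At an eigenvalue $\lambda$ of $M$, its values satisfy
\[
0\le y_{j+1}-|\lambda|=\frac{(y_j-|\lambda|)^2}{2y_j}\le\frac{y_j-|\lambda|}2 .
\]
So $O(\log n)$ iterations give $|M|$ to Frobenius error $1/(1000n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
The output is $(\mu/2)$-centered by Lemmas~\ref{lem:halpern} and~\ref{lem:round}. The cost follows from Lemma~\ref{lem:step}.
\end{proof}

\section{Runtime Analysis}\label{sec:runtime}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:init} with $W=I$. It gives an auxiliary SDP with one more constraint and two more rows, for which we keep the names $m$ and $n$. Its starting pair has $X=I$ and $\|S-I\|_\op\le\theta\le1/2$, so it is $1$-centered. After $O(\log(n/\delta))$ calls to Algorithm~\ref{alg:phase}, the gap is at most $\theta^2$. Lemma~\ref{lem:init} then gives a $\delta$-solution. It remains to bound the cost of one phase.

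\medskip\noindent{\bf Part (i).}
Put $T=\T_\A+n^\omega$. By \eqref{eq:hess}, $\T_H(r)=O^*(rT)$. At the start of the phase, build the structure of Lemma~\ref{lem:inverse} with
\[
s=\min\{m,\lceil\sqrt T\rceil\}.
\]
A solve with one right-hand side costs $O^*(mT/s+ms)=O^*(T+m\sqrt T)$. By Theorem~\ref{thm:phase}, the phase costs
\begin{equation}\label{eq:total}
O^*\Big(\frac ms\,\T_H(s)+ms^{\omega-1}+nm\sqrt T+nT\Big).
\end{equation}
We have $\T_H(s)=O^*(sT)$, $s^{\omega-1}\le s^2=O(T)$ and $n\le\sqrt T$. So \eqref{eq:total} is $O^*((m+n)T)$. This used only $2\le\omega\le3$.

\medskip\noindent{\bf Parts (ii) and (iii).}
We use $9/4$ in place of $\omega$. If $m<n$, both bounds follow from (i), so assume $m\ge n$. Then $s\ge n$. Put $z=\nnz(A)$ in case (ii) and $z=0$ in case (iii), so that $T=O^*(z+n^{9/4})$.

To multiply $H$ by $n$ vectors $h_1,\dots,h_n$, place the matrices $\A(h_i)$ side by side. Multiplying all of them by $S^{-1}$ on the left is one product of an $n\times n$ and an $n\times n^2$ matrix. The same holds on the right after transposing, and for the factors $F,G$ in case (iii). By Fact~\ref{fact:mm},
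\[
\T_H(s)=O^*\big(s(z+n^{17/8})\big).
\]
Next, $s\le m\le n^2$ gives $ms^{5/4}=O(nm\sqrt T)$. Finally,
\[
nm\sqrt T=O^*\big(m(n\sqrt z+n^{17/8})\big)=O^*\big(m(z+n^{17/8})\big).
\]
So \eqref{eq:total} is $O^*((m+n)z+mn^{17/8}+n^{13/4})$.
\end{proof}

\section{Block-Diagonal Programs}\label{sec:block}

In this section the matrices $C$, $A_i$ and $X$ are block diagonal, with blocks of orders $q_1,\dots,q_k$. Put
\[
N=\sum_jq_j^2,\qquad q=\max_jq_j,\qquad T=\T_\A+Nq^{1/4}.
\]
Now $\T_\A=O(\nnz(A)+N)$ for explicit inputs, and $m\le N\le T$. A blockwise matrix product costs $O^*(T)$. Note that $Nq^{1/4}\le N^{9/8}$.

\begin{theorem}[Block-diagonal programs, formal]\label{thm:block}
Let $0<\delta\le0.01$ and $T\le N^{5/4}$. With probability at least $1-\delta$, a $\delta$-solution can be computed in $O^*(N^{13/10}T^{4/5}\log(N/\delta))$ operations. For $\T_\A=O(N^{9/8})$ this is $O^*(N^{11/5}\log(N/\delta))$.
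\end{theorem}

We may assume that $N$ exceeds a large constant.

\subsection{The weighted central path}

We use the barrier $\phi(y)=-\sum_jq_j\log\det S_j(y)$, where $S_j(y)$ is block $j$ of $\A(y)-C$. It is the ordinary log barrier of the matrix of order $N$ in which block $j$ appears $q_j$ times. We store each block once, but \emph{we count all ranks and eigenvalues in this larger matrix}.

Let $W=\bigoplus_jq_jI_{q_j}$. The gradient of $\eta b^\top y+\phi(y)$ is $g_\eta=\eta b-\A^*(WS^{-1})$. The Hessian $H(S)$ is the quadratic form
\[
h\mapsto\sum_jq_j\tr\big[S_j^{-1}\A(h)_jS_j^{-1}\A(h)_j\big].
\]
For positive definite $S,S'$, let $\Lambda(S',S)$ be the vector of logarithms of the eigenvalues of $S^{-1}S'$. The quantity $\|\Lambda(S',S)\|_2$ is a metric \cite[Chapter 6]{bha07}. We use two more known facts.

\begin{fact}[{\cite[Lemmas 5.3 and 5.5]{jklps20}}]\label{fact:short}
Suppose $\|g_\eta(y)\|_{H(S)^{-1}}\le0.1$ and $\|\Lambda(\wt S,S)\|_\infty\le0.01$, where $S=S(y)$. Then $H(\wt S)$ approximates $H(S)$ spectrally within a factor $1.03$. Moreover, the same gradient bound holds at
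\[
\eta'=\eta\Big(1+\frac1{200\sqrt N}\Big),\qquad y'=y-H(\wt S)^{-1}g_{\eta'}(y).
\]
\end{fact}

\begin{fact}[Approximate diagonalization \cite{sob25}]\label{fact:eig}
Given $Z\in\Sym^q$ with $\|Z\|_\op\le2$ and $\epsilon\ge1/N$, one can compute an orthogonal $U$ and a diagonal $D$ with $\|Z-UDU^\top\|_\op\le\epsilon$ in $O^*(q^\omega)$ operations.
\end{fact}

In Fact~\ref{fact:short} we have $\|\nabla\phi\|_{H^{-1}}\le\sqrt N$, so $\|g_{\eta'}(y)\|_{H^{-1}}\le0.106$ and $\|y'-y\|_H\le0.11$. Consecutive slacks therefore satisfy
\begin{equation}\label{eq:move}
\|\Lambda(S(y'),S(y))\|_2\le0.11/0.89\le1/8 .
\end{equation}

\subsection{Low-rank update}

The next lemma is a worst-case form of the rank inequality of \cite{jklps20}, using the dyadic schedule of \cite{lv21}. Put $\xi=1/(100\log_2N)$ and $\bar r=(NT)^{2/5}\le N$. Let $K=2^\ell$ be the largest power of two with $K^2/\xi^2\le\bar r$. Divide the steps into \emph{epochs} of length $K$, with slacks $S_0,\dots,S_{K-1}$. From here on, the subscripts $t,t',u$ denote time. The \emph{level} of $t\ge1$ is the largest $i$ such that $2^i$ divides $t$. The level of $0$ is $\ell$.

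\begin{lemma}[Rank of the updates]\label{lem:rank}
With $O^*(T)$ operations per step, we can maintain $\wt S_t$ such that $\wt S_0=S_0$ and $\|\Lambda(\wt S_t,S_t)\|_\infty\le0.01$. If $t\ge1$ has level $i$, then $\wt S_t-\wt S_{t-1}$ is given in factored form, with rank $r_t\le2\cdot4^i/\xi^2$. In particular $\sum_tr_t\le\bar r$.
\end{lemma}

\begin{proof}
Put $\xi_i=(\ell-i)\xi\le0.01$. We maintain $\|\Lambda(\wt S_t,S_t)\|_\infty\le\xi_i$ at every time $t$ of level $i$.

At such a time $t\ge1$, factor $S_t=LL^\top$ and form $Z=L^{-1}\wt S_{t-1}L^{-\top}$. By \eqref{eq:move}, the eigenvalues of $Z$ lie in $[0.85,1.15]$. Apply Fact~\ref{fact:eig} to each block with $\epsilon=\xi/20$. Obtain $D'$ from $D$ by replacing with $1$ every entry whose logarithm exceeds $\xi_i-\xi/4$ in absolute value. Set
\[
\wt S_t=\wt S_{t-1}+LU(D'-D)U^\top L^\top .
\]
By Weyl's inequality, the error $\epsilon$ moves the logarithm of each eigenvalue by less than $\xi/4$. So the invariant holds. For the same reason, $r_t$ is at most the number of entries of $\Lambda(\wt S_{t-1},S_t)$ of absolute value above $\xi_i-\xi/2$.

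To bound this number, let $t'=t-2^i$, whose level exceeds $i$. By \eqref{eq:move}, $\|\Lambda(S_{t'},S_t)\|_2\le2^i/8$. So at most $4^i/\xi^2$ entries of this vector exceed $\xi/2$ in absolute value. We also have $\|\Lambda(\wt S_{t'},S_{t'})\|_\infty\le\xi_i-\xi$. By the min-max principle, at most $4^i/\xi^2$ entries of $\Lambda(\wt S_{t'},S_t)$ exceed $\xi_i-\xi/2$ in absolute value.

A symmetric perturbation of rank $r$ increases the number of eigenvalues outside an interval by at most $r$. Strictly between $t'$ and $t$ there are $2^{i-j-1}$ times of each level $j<i$. By induction on $t$,
\[
r_t\le\frac{4^i}{\xi^2}+\sum_{j<i}2^{i-j-1}\cdot\frac{2\cdot4^j}{\xi^2}\le\frac{2\cdot4^i}{\xi^2}.
\]
An epoch has $K/2^{i+1}$ times of level $i<\ell$. Hence $\sum_tr_t\le K^2/\xi^2\le\bar r$.
\end{proof}

\subsection{Maintaining the inverse}

\begin{lemma}[Cost of an epoch]\label{lem:epoch}
One epoch can be carried out in $O^*(NT)$ operations.
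\end{lemma}

\begin{proof}
Write $H_t=H(\wt S_t)$.

\medskip\noindent{\bf Part 1. The change in the Hessian.}
Let $Y,Y'$ be block $j$ of $\wt S_{t-1}^{-1}$ and $\wt S_t^{-1}$. By the Woodbury identity, $Y'-Y=V\Gamma V^\top$ with $\Gamma$ symmetric and invertible, where $V$ has as many columns as the update of that block. For symmetric $A$,
\[
\tr[Y'AY'A]-\tr[YAYA]=\tr[(Y'-Y)A(Y'+Y)A]=\tr\big[\Gamma\,(AV)^\top(Y+Y')(AV)\big].
\]
Hence $H_t-H_{t-1}=F_t\Delta_tF_t^\top$. Here $F_t^\top h$ lists the entries of $\A(h)_jV$ over all blocks, and $\Delta_t$ is the direct sum of the invertible matrices $q_j\,\Gamma\otimes(Y+Y')$. Each column of $V$ contributes $q_j$ entries, so $F_t$ has exactly $r_t$ columns.

Let $F=[F_1,\dots,F_t]$ and $\Delta=\bigoplus_{u\le t}\Delta_u$. Multiplying a vector by $F$ or $F^\top$ takes one application of $\A^*$ or $\A$ and one product per block. Cutting these products into squares, the cost is $O^*(T+\bar rq^{1/4})=O^*(T)$.

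\medskip\noindent{\bf Part 2. Solves with $H_0$.}
Pad $H_0$ with an identity block to order $N$. Build the structure of Lemma~\ref{lem:inverse} for every power of two $s\le2\sqrt T\,\bar r^{3/8}$. These values are at most $N$, because $T\le N^{5/4}$. Since $\bar r\le T^{4/5}$, they also satisfy $s^{5/4}=O(T)$. So all builds cost $O^*(NT)$.

For $1\le r\le\bar r$ right-hand sides, use the power of two $s\in[\sqrt T\,r^{3/8},\,2\sqrt T\,r^{3/8})$, which is at least $r$. The solve costs
\begin{equation}\label{eq:solve}
O^*\big(NrT/s+Nsr^{1/4}\big)=O^*\big(N\sqrt T\,r^{5/8}\big).
\end{equation}
This also bounds $rT$, because $s\le N$.

\medskip\noindent{\bf Part 3. Solves with $H_t$.}
Let $M_t=\Delta^{-1}+F^\top H_0^{-1}F$. It is invertible, since $\det H_t=\det H_0\det\Delta\det M_t$. The Woodbury identity gives
\[
H_t^{-1}=H_0^{-1}-H_0^{-1}FM_t^{-1}F^\top H_0^{-1}.
\]
We store $M_t^{-1}$ explicitly. The matrix $M_{t-1}$ is a leading block of $M_t$. The $r_t$ new columns require $F^\top H_0^{-1}F_t$, whose cost is bounded by \eqref{eq:solve}. The block inversion formula then gives $M_t^{-1}$ in $O^*(\bar r^2r_t^{1/4})$ operations. The step itself takes two solves with $H_0$, one product with $M_t^{-1}$, and $O^*(T)$ further work.

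\medskip\noindent{\bf Combining the parts.}
By Lemma~\ref{lem:rank}, a step of level $i$ costs $O^*(N\sqrt T\,4^{5i/8}+\bar r^24^{i/4})$. Summing over the $O(K/2^i)$ steps of each level gives $O^*(N\sqrt T\,K^{5/4}+K\bar r^2)$. Since $K\le(NT)^{1/5}$, we have $K^{5/4}\le\sqrt T$ and $K\bar r^2\le NT$. So the epoch costs $O^*(NT)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
Apply Lemma~\ref{lem:init} with $W=\bigoplus_jq_jI_{q_j}$. It adds two blocks of order one, and we keep our notation for the auxiliary program. There $b=\A^*(W)$, and the starting slack has $\|S-I\|_\op\le\theta$. For every $h$,
\[
g_1^\top h=\sum_jq_j\big\langle S_j-I,\ S_j^{-1/2}\A(h)_jS_j^{-1/2}\big\rangle\le\theta\sqrt N\,\|h\|_H\le0.1\|h\|_H .
\]
So Fact~\ref{fact:short} applies from $\eta=1$. After $O(\sqrt N\log(N/\delta))$ steps we have $\eta\ge2N/\theta^2$.

With one more build, compute $h=-H(S)^{-1}g_\eta$ exactly, and set
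\[
X=\eta^{-1}WS^{-1}\big(S-\A(h)\big)S^{-1}.
\]
Then $\A^*(X)=\eta^{-1}(\A^*(WS^{-1})+g_\eta)=b$. Since $\|h\|_H\le0.1$, we have $-0.1S\preceq\A(h)\preceq0.1S$. Thus $X\succeq0$ and $\langle X,S\rangle\le1.1N/\eta\le\theta^2$, and Lemma~\ref{lem:init} gives a $\delta$-solution.

The number of epochs is $O^*(\sqrt N(NT)^{-1/5}\log(N/\delta))$. Lemma~\ref{lem:epoch} gives the stated cost.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
The theta function maximizes the sum of the entries of $X\succeq0$ subject to $\tr X=1$ and $X_{ij}=0$ for every edge $ij$. Here $R=1$, and $X_0=I/n$ is feasible.

For the sum-of-squares relaxation, index $X$ by the subsets of $[v]$ of size at most $d$, so that $n=O(v^d)$. The diagonal entries must equal $1$. Entries whose two index sets have the same symmetric difference must be equal. We impose this by equating each entry above the diagonal with one representative of its class. Here $R=n$, and $X_0=I$ is feasible.

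In both cases the constraints are linearly independent, and $m$ and $\nnz(A)$ are $O(n^2)$. By Theorem~\ref{thm:main}(ii), a $\delta$-solution $X$ costs $O^*(n^{33/8}\log(n/\delta))$ operations.

It remains to make $X$ exactly feasible. For theta, zero the edge entries and correct the trace in one diagonal entry. For sum-of-squares, reset the diagonal and copy each representative to its class. The result $X'$ satisfies the equations, and $\|X'-X\|_\op\le\gamma$ for some $\gamma=n^{O(1)}\delta$. Since $X_0\succeq I/n$, the matrix $(X'+n\gamma X_0)/(1+n\gamma)$ is feasible. Its value is within $n^{O(1)}\delta\|C\|_\op$ of optimal. So additive error $\epsilon\|C\|_\op$ costs $O^*(n^{33/8}\log(n/\epsilon))$.
\end{proof}

If the theta program is strengthened by $X_{ij}\ge0$, each inequality needs a slack block of order one. Then $N=O(n^2)$, and Theorem~\ref{thm:block} finds a $\delta$-solution in $O^*(n^{4.4}\log(n/\delta))$ operations.

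\section{Initialization}\label{sec:init}

The following is \cite[Lemma 9.1]{jklps20}, adapted to allow weights.

\begin{lemma}[Initialization]\label{lem:init}
Let $W\succeq I$ be diagonal, and put $\nu=\tr W$ and $\theta=\delta/(4\nu^2)$. Let $\widehat C=C/\|C\|_F$, or $\widehat C=0$ if $C=0$. Consider the auxiliary SDP of order $n+2$ with data
\begin{gather*}
\overline A_i=\diag\big(A_i,\ 0,\ b_i/R-\langle A_i,W\rangle\big)\quad(i\in[m]),\qquad\overline A_{m+1}=\diag(I,1,0),\\
\overline b=(b/R,\ \nu+1),\qquad\overline C=\diag(\theta\widehat C,0,-1).
\end{gather*}
\begin{enumerate}
\item Its constraints are linearly independent. Applying its constraint map or the adjoint takes one application of $\A$ or $\A^*$ and $O(m+n)$ further arithmetic operations.
\item The pair $\overline X=\diag(W,1,1)$, $\overline S=\diag(I-\theta\widehat C,1,1)$ is affine-feasible, with $\overline y=(0,\dots,0,1)$.
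\item Suppose a feasible solution is within $\theta^2$ of optimal and has top-left $n\times n$ block $X$. Then $RX$ is a $\delta$-solution of the original SDP.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims follow by inspection. For the third, let $\sigma\ge0$ be the last diagonal entry of the solution, and let $X^*$ be optimal for the original SDP. Since $\tr X^*/R\le n\le\nu$, the matrix $\diag(X^*/R,\ \nu+1-\tr X^*/R,\ 0)$ is feasible. Hence
\[
\theta\langle\widehat C,X\rangle-\sigma\ge\theta\langle\widehat C,X^*\rangle/R-\theta^2 .
\]
Dropping $\sigma$ gives $\langle C,RX\rangle\ge\OPT-\theta\|C\|_FR\ge\OPT-\delta\|C\|_\op R$.

We have $\|\widehat C\|_\op\le1$ and $\tr X\le\nu+1$. So the same inequality gives $\sigma\le\theta(\nu+1)+\theta n+\theta^2\le4\nu\theta$. The constraints say that $\A^*(RX)-b=\sigma(R\A^*(W)-b)$. The $\ell_1$ norm of this vector is at most
\[
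4\nu\theta\Big(R\nu\sum_i\|A_i\|_1+\|b\|_1\Big)\le\delta\Big(R\sum_i\|A_i\|_1+\|b\|_1\Big).\qedhere
\]
\end{proof}

\end{document}
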